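# Sublinear Queries in Almost-Linear Space for 3SUM-Indexing, Set Disjointness and Gapped String Indexing

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that, for every $\varepsilon>0$, 3SUM-Indexing can be solved with $n^{1+\varepsilon}$ space and $n^{1-\Omega(1)}$ cell probes. Previous solutions with polynomially sublinear queries need more than $n^{3/2}$ space.

The proof uses a new encoding for inner products. On the word RAM, the same encoding answers disjointness queries in polynomially sublinear time after almost-linear preprocessing. This refutes the $v$-hinted Mv conjecture for every hint size.

We also give a word-RAM index for Gapped String Indexing with $O(n)$ space and polynomially sublinear query time.

## 1. Results

Words and cells have logarithmically many bits, and $\tilde O$ hides polylogarithmic factors. Our randomized structures use randomness only in preprocessing. With high probability they answer *all* queries correctly.

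### 1.1 3SUM-Indexing

The task is to preprocess sets $A,B$ of $n$ integers into $S$ words, so that the query "is $c\in A+B$?" costs $T$. Bille et al. [BGL+24] showed that this problem is equivalent to Shifted Set Intersection, and built their gapped string index on it. The known bounds, up to polylogarithmic factors, are:

| Source | Tradeoff | Space needed for $T=n^{1-\Omega(1)}$ |
|---|---|---|
| [GGH+20, KP19], using [FN99] | $TS^3=n^6$ | above $n^{5/3}$ |
| Dinur and Golovnev [DG25] | $TS=n^{5/2}$ | above $n^{3/2}$ |

Both use function inversion. Even Hellman's tradeoff for random functions, $TS^2=n^4$, stops at $n^{3/2}$. To our knowledge, no polynomial improvement over scanning the input was known below that space. This includes the cell-probe model, in which the standard conjectures on the problem are stated. The recent subquadratic 3SUM algorithm leaves 3SUM-Indexing unaffected [AV26].

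**Theorem 1.** For every $\varepsilon>0$ there is $\delta>0$ with the following property. Sets $A,B$ of $n$ integers of magnitude $n^{O(1)}$ can be preprocessed in randomized $O(n^{1+\varepsilon})$ time and space so that $O(n^{1-\delta})$ cell probes decide whether $c\in A+B$, and find a witness if so.

The Demaine–Vadhan conjecture $ST=\tilde\Omega(n^2)$ [DV01] forbids $n^{1-\Omega(1)}$ probes in space $n^{1+o(1)}$. If it holds, Theorem 1 covers every space exponent at which polynomially sublinear queries are possible.

### 1.2 Set disjointness

Given $N$ subsets of $[H]$, we want to decide quickly whether two specified sets intersect. Equivalently, we want single entries of an $N\times H\times N$ Boolean matrix product.

Alman and Vassilevska Williams [AV26] obtained polynomially sublinear queries after $N^{2-\Omega(1)}$ preprocessing time when $H\le N^{0.12}$. Majdoddin [Maj26] extended the range to $H\le N^{0.172}$. We make the preprocessing almost linear in the matrix size $NH$ and remove the thinness condition.

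**Theorem 2.** For every $\varepsilon>0$ there is $\delta>0$ with the following property. If $N^\varepsilon\le H\le N^{O(1)}$, then $N$ subsets of $[H]$ can be preprocessed in randomized $O(N^{1+\varepsilon}H)$ time and space so that a disjointness query takes $O(H/N^\delta)$ time on the word RAM.

In the *$v$-hinted Mv* problem one receives an $n\times n^\tau$ Boolean matrix, then an $n^\tau\times n$ Boolean matrix (the hint), and then an index. One must output that column of the product. Conjecture 5.2 of [BNS19] asserts that processing the hint takes $n^{\omega(1,1,\tau)-o(1)}\ge n^{2-o(1)}$ time, or the last phase takes $n^{1+\tau-o(1)}$ time.

The conjecture was known to fail for $\tau<0.172$ [AV26, Maj26]. Its main applications use $\tau\approx0.53$.

**Corollary.** For randomized algorithms, the $v$-hinted Mv conjecture is false for every $0<\tau<1$.

*Proof.* Apply Theorem 2 to the rows of the first matrix and the columns of the second, with $\varepsilon<\min(\tau,1-\tau)$. The hint is processed in time $O(n^{1+\tau+\varepsilon})=n^{2-\Omega(1)}$. The last phase makes $n$ queries, in total time $O(n^{1+\tau-\delta})$. ∎

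### 1.3 Gapped String Indexing

We preprocess a string of length $n$. A query $(P_1,P_2,[\alpha,\beta])$ asks for the pairs of positions $i\le j$ such that $P_1$ occurs at $i$, $P_2$ occurs at $j$, and $j-i\in[\alpha,\beta]$. Let $\mathrm{occ}$ be their number. Apart from the time to read the patterns, the known bounds for $0\le x\le1$ are:

- space $\tilde O(\min(n^{2-x/3},n^{3-2x}))$ and time $\tilde O(n^x(\mathrm{occ}+1))$ [BGL+24];
- space $\tilde O(n^{2-x})$ and time $\tilde O(\min(n^{3x},n^{1/2+x})+n^{2x}\mathrm{occ})$ [DGYZ26].

Neither is sublinear in space $\tilde O(n)$. In space $n^{1+\varepsilon}$ with $\varepsilon<1/2$, they are sublinear only for $\mathrm{occ}<n^{\varepsilon/2}$.

**Theorem 3.** The following hold on the word RAM.

**(a)** For an absolute constant $\delta_0>0$, a deterministic index of $O(n)$ words computes $\mathrm{occ}$ in time $O(|P_1|+|P_2|+n^{1-\delta_0})$. It reports the pairs in $O(n^{1-\delta_0})$ further time each.

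**(b)** For every $\varepsilon>0$ there are $\delta>0$ and an index, built in randomized $O(n^{1+\varepsilon})$ time and space, that reports all pairs in time $O(|P_1|+|P_2|+n^{1-\delta}+n^\varepsilon\,\mathrm{occ})$.

### 1.4 Scope and method

All our savings $\delta$ are very small. In the thin range, the queries of [AV26] are much faster than ours and also count. Theorem 1 bounds only the probes of a query: its decoder runs in polynomial, but not sublinear, time. A word-RAM version of Theorem 1 remains open.

We view the input vectors as functions $u_i(s)$ and $v_j(s)$ on a small set, and encode each family in one table of almost-linear size. Every pair $(i,j)$ determines a small set of table positions. On these positions the first table equals $u_i$ plus an error, and the second equals $v_j$ plus an error.

The errors lie in spaces of polynomially smaller dimension, so a few probes determine them. They also average to zero, which removes the cross terms when the tables are multiplied. Storing the pointwise product of the two tables therefore serves all $N^2$ pairs.

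Storing part of a bilinear computation and leaving a cheap remainder to the query is the idea behind [AV26]. Our encoding draws on Reed–Muller local decoding, on the use of base-$p$ digits in lifted codes [GKS13], and on the monomial counting of [CLP17, AW17]. Theorem 3(a) uses a separate argument, based on the non-rigidity of Fourier matrices [DL20].

## 2. The encoding

### 2.1 Constants

Fix $0<\eta\le1/100$ and put $k=\lceil1/\eta\rceil$. Let $p$ be a large prime depending only on $\eta$. Put
$$F=\mathbb F_{p^k},\qquad w=\lfloor\eta p/(2k)\rfloor,\qquad \mathcal R=\Big\{\sum_{a=0}^{k-4}r_ap^a:\ 0\le r_a<w\Big\}.$$
Write $\operatorname{wt}(r)$ for the base-$p$ digit sum of $r$. Every $r\in\mathcal R$ satisfies
$$r<p^{k-3}/2,\qquad \operatorname{wt}(r)\le kw. \tag{1}$$

Let $\mathcal U\subset F[y]$ be the span of $\{y^r:r\in\mathcal R\}$. It contains the constants. It is closed under translation, because
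$$(y+z)^r=\prod_a\big(y^{p^a}+z^{p^a}\big)^{r_a}.$$
Its elements have degree below $|F|$, so they are determined by their values on $F$. Hence there is $\Gamma\subset F$ of size $w^{k-3}$ such that evaluation $\mathcal U\to F^\Gamma$ is a bijection.

We take $p$ large enough that
$$|\Gamma|^{1-4\eta}/2\ge|F|^{1-8\eta},\qquad 2k\ln p\le\eta^3p. \tag{2}$$
The first condition is achievable because $\log|\Gamma|/\log|F|\to(k-3)/k\ge1-3\eta$ as $p\to\infty$. Hidden constants may depend on $\eta$.

### 2.2 Parameters depending on $N$

Let $N$ be large. Let $m$ be the least multiple of $p^3$ such that $M=|F|^m$ satisfies $M^{1-8\eta}\ge N$. Put
$$G=(\mathbb F_p^*)^m,\qquad D=|G|,\qquad g=\exp\big(\eta^2m/(2p^2)\big).$$
Then $M=O(N^{1+9\eta})$ and $D\le M^\eta=O(N^{2\eta})$. Also $g=\Theta(N^\gamma)$ for a constant $0<\gamma<\eta/2$. The factor $g$ will be our saving.

Split the $m$ coordinates into groups of size $p^3$. Let $\Lambda$ be the set of vectors in $(F^*)^m$ that are constant on each group. By (2),
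$$|\Lambda|=(p^k-1)^{m/p^3}\le g^\eta .$$
Both $D$ and $|\Lambda|$ are $\pm1$ modulo $p$, so they are invertible in $F$.

**Exponents.** Let $\Omega=\{0,\dots,p-2\}^m$. The monomials $s^\Delta=\prod_l s_l^{\Delta_l}$, for $\Delta\in\Omega$, are the distinct characters of $G$. Write $|\Delta|=\sum_l\Delta_l$, whose average over $\Omega$ is $\mu=(p-2)m/2$. Let $Q(\Delta)=\{l:\Delta_l\ge kw\}$, and define
$$\mathcal T=\{\Delta\in\Omega:\ |Q(\Delta)|\ge(1-2\eta)m,\ \ |\Delta|\le\mu+\eta m/2\},$$
$$\mathcal J=\{\Delta\in\Omega:\ |\Delta|\le\mu-\eta m/2\}.$$
The data will use exponents in $\mathcal T$, and the errors will use exponents in $\mathcal J$. A uniformly random coordinate is below $kw$ with probability at most $\eta$. For large $N$, Hoeffding's inequality gives
$$|\mathcal T|\ge3D/4,\qquad|\mathcal J|\le D/g. \tag{3}$$

**Indices.** Greedily choose a code $\mathcal C\subset\Gamma^m$ of $N$ words with pairwise Hamming distance greater than $4\eta m$. Each chosen word excludes at most $2^m|\Gamma|^{4\eta m}$ words, so (2) guarantees that $N$ words can be chosen. This takes $\tilde O(M^{1+5\eta})$ time. We identify the $N$ input indices with $\mathcal C$.

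### 2.3 The tables

The input to the encoding consists of vectors $\hat u_i(\Delta),\hat v_j(\Delta)\in F^h$, for $i,j\in\mathcal C$ and $\Delta\in\mathcal T$. They define functions $G\to F^h$:
$$u_i(s)=\sum_{\Delta\in\mathcal T}\hat u_i(\Delta)s^\Delta,\qquad v_j(s)=\sum_{\Delta\in\mathcal T}\hat v_j(\Delta)s^{-\Delta}.$$

Fix $\Delta\in\mathcal T$ and let $Q=Q(\Delta)$. The restrictions $i|_Q$ of the codewords have pairwise distance greater than $2\eta m$. So the Hamming balls of radius $\eta m$ around them in $\Gamma^Q$ are disjoint.

Let $U_\Delta$ be the unique $F^h$-valued polynomial in the variables $(y_l)_{l\in Q}$, with all exponents in $\mathcal R$, whose values on $\Gamma^Q$ are:

- $\hat u_i(\Delta)$ on the whole ball around $i|_Q$, for each $i\in\mathcal C$;
- zero outside these balls.

Regard $U_\Delta$ as a polynomial on $F^m$. Define $V_\Delta$ from the $\hat v_j(\Delta)$ in the same way.

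Products and quotients of vectors in $F^m$ are taken coordinatewise, and $\langle\cdot,\cdot\rangle$ is the standard bilinear form on $F^h$. For $s\in G$, $y\in F^m$ and $\lambda\in\Lambda$, set
$$\Phi(s,y)=\sum_{\Delta\in\mathcal T}s^\Delta U_\Delta(y),\qquad \Psi(s,y)=\sum_{\Delta\in\mathcal T}s^{-\Delta}V_\Delta(y),$$
$$W(\lambda,s,y)=\big\langle\Phi(s,y),\ \Psi(s,\lambda sy)\big\rangle .$$
**We store all values of $u_i$, $v_j$, $\Phi$, $\Psi$ and $W$.**

To tabulate $U_\Delta$ or $V_\Delta$, apply the fixed interpolation map $F^\Gamma\to F^F$ one coordinate at a time. This takes $\tilde O(Mh)$ time for each $\Delta$. The stored tables then take $\tilde O(D^2Mh)$ time, directly from their definitions. Including the code, the total time and space are
$$\tilde O(M^{1+5\eta}h)=O(N^{1+15\eta}h). \tag{4}$$

### 2.4 The errors

**Lemma 4.** For $i\in\mathcal C$ and $\Delta\in\mathcal T$, the polynomial $U_\Delta(i+z)-\hat u_i(\Delta)$ contains only monomials $z^r$ such that $r\in\mathcal R^m$, $\operatorname{supp}(r)\subseteq Q(\Delta)$ and $|\operatorname{supp}(r)|>\eta m$. The same holds for $V_\Delta(j+z)-\hat v_j(\Delta)$.

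*Proof.* The first two conditions hold because $\mathcal U$ is closed under translation and $U_\Delta$ uses only the variables in $Q(\Delta)$.

Let $X\subseteq Q(\Delta)$ have size at most $\eta m$. In $U_\Delta$, substitute $y_l=i_l$ for all $l\notin X$. The result has exponents in $\mathcal R$ and equals $\hat u_i(\Delta)$ on all of $\Gamma^X$. By uniqueness of interpolation, it is the constant polynomial $\hat u_i(\Delta)$. Hence $U_\Delta(i+z)-\hat u_i(\Delta)$ has no monomial supported inside $X$. ∎

Fix a query $(i,j)\in\mathcal C^2$, and define the errors
$$E_\lambda(s)=\Phi\Big(s,\ i+\frac j{\lambda s}\Big)-u_i(s),\qquad E'_\lambda(s)=\Psi(s,\ j+\lambda si)-v_j(s).$$
Any one of these values can be read with $O(h)$ lookups.

**Lemma 5.**

1. Each $E_\lambda$ is a combination of the monomials $s^\Delta$ with $\Delta\in\mathcal J$. Each $E'_\lambda$ is a combination of the monomials $s^{-\Delta}$ with $\Delta\in\mathcal J$.
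2. For every $s\in G$, $\ \sum_{\lambda\in\Lambda}E_\lambda(s)=\sum_{\lambda\in\Lambda}E'_\lambda(s)=0$.

*Proof.* By Lemma 4, $E_\lambda(s)$ is a sum of terms $c\,\lambda^{-r}s^{\Delta-r}$, and $E'_\lambda(s)$ is a sum of terms $c\,\lambda^{r}s^{-(\Delta-r)}$. Here $\Delta\in\mathcal T$, the vector $r$ is as in Lemma 4, and $c\in F^h$ does not depend on $\lambda$ or $s$.

(1) Since $s_l\in\mathbb F_p$, we have $s_l^{r_l}=s_l^{\operatorname{wt}(r_l)}$. Thus $s^{\Delta-r}=s^{\Delta'}$, where $\Delta'_l=\Delta_l-\operatorname{wt}(r_l)$. On the support of $r$ we have $\Delta_l\ge kw\ge\operatorname{wt}(r_l)\ge1$. So $\Delta'\in\Omega$ and
$$|\Delta'|\le|\Delta|-\eta m\le\mu-\eta m/2 .$$
That is, $\Delta'\in\mathcal J$.

(2) The sum $\sum_{\lambda\in\Lambda}\lambda^{\pm r}$ factors over the groups of coordinates. Choose a group that meets the support of $r$, and let $\rho$ be the sum of the $r_l$ in that group. By (1), $0<\rho<p^k/2<|F|-1$. The factor of this group is $\sum_{x\in F^*}x^{\pm\rho}=0$. ∎

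Since $\lambda s\,(i+j/(\lambda s))=j+\lambda si$, we have
$$W\Big(\lambda,s,\ i+\frac j{\lambda s}\Big)=\big\langle u_i(s)+E_\lambda(s),\ v_j(s)+E'_\lambda(s)\big\rangle .$$
Sum over $\lambda$. The cross terms vanish by Lemma 5(2), which gives the main identity:
$$\boxed{\ \langle u_i(s),v_j(s)\rangle=\frac1{|\Lambda|}\sum_{\lambda\in\Lambda}\Big[W\Big(\lambda,s,\ i+\frac j{\lambda s}\Big)-\langle E_\lambda(s),E'_\lambda(s)\rangle\Big]\ } \tag{5}$$

**Lemma 6.** For each $\lambda$, all coefficients of $E_\lambda$ and $E'_\lambda$ can be computed with $O(|\mathcal J|h)$ lookups and $\tilde O(|\mathcal J|h)$ time.

*Proof.* This is standard interpolation on a downward-closed set. List $\mathbb F_p^*$ as $\sigma_0,\dots,\sigma_{p-2}$. Read $E_\lambda$ at the points $(\sigma_{\Delta_1},\dots,\sigma_{\Delta_m})$ for $\Delta\in\mathcal J$. We must solve a linear system with matrix $\mathsf V^{\otimes m}[\mathcal J,\mathcal J]$, where $\mathsf V=(\sigma_a^{\,b})_{a,b}$ is a Vandermonde matrix.

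The leading principal minors of $\mathsf V$ are nonzero. So $\mathsf V=\mathsf L\mathsf U$, with $\mathsf L$ lower triangular, $\mathsf U$ upper triangular, and both invertible. Since $\mathcal J$ is downward closed, the rows of $\mathsf L^{\otimes m}$ and the columns of $\mathsf U^{\otimes m}$ indexed by $\mathcal J$ are supported in $\mathcal J$. Therefore
$$\mathsf V^{\otimes m}[\mathcal J,\mathcal J]=\mathsf L^{\otimes m}[\mathcal J,\mathcal J]\cdot\mathsf U^{\otimes m}[\mathcal J,\mathcal J].$$
For the same reason, each factor is the product of its $m$ single-coordinate operators restricted to $\mathcal J$. These $2m$ matrices are triangular and invertible, with at most $p$ nonzero entries per row. Solve by substitution.

For $E'_\lambda$, use the same points and the Vandermonde matrix of the $\sigma_a^{-1}$. ∎

## 3. Set disjointness: proof of Theorem 2

Take $\eta\le\min(\varepsilon/16,\,1/100)$. Then $H\ge N^\varepsilon\ge Dg$ for large $N$.

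First consider inner products between two families of $N$ vectors in $F^H$. Pad each vector with zeros and cut it into $|\mathcal T|$ pieces of length $h=\lceil H/|\mathcal T|\rceil=O(H/D)$. Use the pieces as the coefficients $\hat u_i(\Delta)$ and $\hat v_j(\Delta)$.

Sum (5) over $s\in G$ and apply orthogonality of characters:
$$\sum_{\Delta\in\mathcal T}\langle\hat u_i(\Delta),\hat v_j(\Delta)\rangle=\frac1{|\Lambda|}\sum_{\lambda}\Big[\frac1D\sum_{s\in G}W\Big(\lambda,s,\ i+\frac j{\lambda s}\Big)-\sum_{\Delta\in\mathcal J}\langle\hat E_\lambda(\Delta),\hat E'_\lambda(\Delta)\rangle\Big].$$
Here $\hat E_\lambda(\Delta)$ and $\hat E'_\lambda(\Delta)$ are the coefficients of $s^\Delta$ and $s^{-\Delta}$, respectively. The left side is the desired inner product. By Lemma 6 and (3), the right side can be evaluated in time
$$\tilde O\big(|\Lambda|(D+|\mathcal J|h)\big)=\tilde O(H/g^{1-\eta}).$$

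For disjointness, use the indicator vectors of the sets in both families. Multiply each coordinate in the first family by an independent uniform element of $F$. Disjoint sets have inner product zero, and intersecting sets have a uniformly random inner product. With $O(\log N)$ independent copies, every intersecting pair is detected with high probability.

The preprocessing bound follows from (4), and we may take $\delta=\gamma/2$. ∎

## 4. 3SUM-Indexing: proof of Theorem 1

Hashing turns 3SUM into inner products of sparse vectors, for which the small saving of Theorem 2 is not enough. However, (5) yields a whole batch of inner products at once, at a very low cost in probes for each.

**Lemma 7.** Let $K=\lceil D/2\rceil$ and $h\le g$. Two families of $N$ arrays $x_i,x'_j:\{0,\dots,K-1\}\to F^h$ can be preprocessed in $O(N^{1+15\eta}h)$ time and space with the following guarantee. Given $(i,j)$, all $K$ values $\langle x_i(t),x'_j(t)\rangle$ are determined by $O(Kg^\eta)$ probes.

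*Proof.* The characters $s^\Delta$ with $\Delta\in\mathcal T$ are linearly independent. So there is $G_1\subseteq G$ of size $|\mathcal T|$ on which their combinations take arbitrary prescribed values. The characters $s^{-\Delta}$ have the same property on $G_1^{-1}$. By (3), $G_1\cap G_1^{-1}$ contains $K$ points $s_0,\dots,s_{K-1}$.

Choose coefficients such that $u_i(s_t)=x_i(t)$ and $v_j(s_t)=x'_j(t)$. This takes $O(D^3+ND^2h)$ time by Gaussian elimination. Then build the tables of Section 2.

A query recovers all the errors by Lemma 6, reads the required values of $W$, and evaluates (5) at each $s_t$. The number of probes is
$$O\big(|\Lambda|(|\mathcal J|h+D)\big)=O(Dg^\eta). \qquad ∎$$

The rest of the proof is a two-level hashing reduction in the style of [Păt10, KPP16]. Take $\eta\le\min(\varepsilon/20,\,1/100)$ and $N=\lceil n^{1+\eta}\rceil$. Put
$$d=\lfloor g^{1/5}\rfloor,\qquad h=d^5.$$
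For large $n$, we have $h\le g\le n^\eta$ and $d=n^{\Omega(1)}$. Only $n^{O(1)}$ queries $c$ lie within the range of possible sums, and we reject the others immediately. We will use that a nonzero integer of magnitude $n^{O(1)}$ has $O(\log n)$ prime factors.

**Rounds.** In a round, choose a random prime $\pi\in[n/(2d),\,n/d]$. Partition $A$ and $B$ into residue classes $A_x,B_x$, for $x\in\mathbb Z_\pi$. Empty every class with more than $d^2$ elements, and store the remaining classes.

Two distinct elements collide with probability $\tilde O(d/n)$. So the class of a fixed element has expected size $\tilde O(d)$, and by Markov's inequality it is emptied with probability $o(1)$. We use $O(\log n)$ independent rounds. With high probability, every pair in $A\times B$ survives in some round.

It now suffices to determine, in each round, all $x$ such that $c\in A_x+B_{c-x}$.

**Trials.** Fix a round. In a trial, choose a random prime $q\in[h/2,h]$ and independent uniform $r_a,r'_b\in F$ for $a\in A$ and $b\in B$. Let $\mathbf e_0,\dots,\mathbf e_{h-1}$ be the standard basis of $F^h$. For $x\in\mathbb Z_\pi$ and $z\in\mathbb Z_q$, put
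$$f_x=\sum_{a\in A_x}r_a\,\mathbf e_{a\bmod q},\qquad f'_{x,z}=\sum_{b\in B_x}r'_b\,\mathbf e_{(z-b)\bmod q}.$$
Then
$$\langle f_x,\ f'_{c-x,\,c}\rangle=\sum_{\substack{a\in A_x,\ b\in B_{c-x}\\ a+b\equiv c\ (\mathrm{mod}\ q)}}r_ar'_b. \tag{6}$$

- If $c\in A_x+B_{c-x}$, then (6) is a nonzero quadratic polynomial in the random coefficients. Its value is nonzero with probability at least $1-2/|F|\ge0.9$.
- Otherwise, (6) is zero unless $q$ divides one of at most $d^4$ nonzero integers $a+b-c$. This has probability $\tilde O(d^4/h)=o(1)$.

Take the majority over $O(\log n)$ independent trials. With high probability, this correctly decides whether $c\in A_x+B_{c-x}$, simultaneously for all rounds, all $x$ and all $c$.

**Evaluating a trial.** Apply Lemma 7 to the arrays
$$t\mapsto f_{i+t}\quad(i\in\mathbb Z_\pi),\qquad\qquad t\mapsto f'_{j-t,\,z}\quad(j\in\mathbb Z_\pi,\ z\in\mathbb Z_q).$$
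Each family has at most $\pi q\le N$ arrays.

Given $c$, query the first array $i$ against the second array $(j,z)=(c-i,\,c)$, for $i=0,K,2K,\dots$ below $\pi$. This yields (6) for every $x$. Since $K=O(n^{3\eta})$ is less than $\pi$, it takes $O(\pi g^\eta)$ probes.

**Totals.** Over all rounds and trials, the number of probes is
$$\tilde O(ng^\eta/d)=\tilde O(n/g^{1/5-\eta})=O(n^{1-\gamma/6}).$$
A witness is found by reading one successful pair of classes, with $O(d^2)$ more probes. Preprocessing takes $\tilde O(N^{1+15\eta}h)=O(n^{1+\varepsilon})$ time and space. ∎

Once the primes have been read, the probes for the decision problem are non-adaptive.

## 5. Convolution from a sublinear summary

For Theorem 3(a) we cannot afford even a linear-size table for each pair of sets. We need a summary of sublinear size that works together with access to the inputs.

**Lemma 8.** There is a constant $0<\gamma_1<1$ with the following property. Let $f_1,f_2$ be integer sequences of length $n$ with entries of magnitude at most $n$. There is a summary of $O(n^{1-\gamma_1})$ words, computable in polynomial time, from which any entry of the convolution $f_1*f_2$ can be computed with $\tilde O(n^{1/3})$ time and evaluations of $f_1,f_2$.

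We use the following result.

**Theorem (Dvir and Liu [DL20]).** There are $c_1,c_2>0$ such that the following holds for every $\theta>0$ and all sufficiently large $t$. The $t\times t$ discrete Fourier matrix is the sum of a matrix of rank at most $t/\exp(\theta^{c_1}(\log t)^{c_2})$ and a matrix with at most $t^\theta$ nonzero entries in each row and column. Both can be taken over a cyclotomic field.

We apply it at one constant size and amplify the saving by Kronecker powers (compare [Alm21]).

*Proof of Lemma 8.* Fix a large constant $q$ and put $t=2q$, so that $8t^{1/4}\le q^{1/3}$ and the $t\times t$ Fourier matrix can be written as
$$\mathsf F=\mathsf P\mathsf R+\mathsf S.$$
Here $\mathsf R$ has at most $t/8^{16}$ rows, and $\mathsf S$ has at most $t^{1/16}$ nonzero entries per row. In this proof, $m$ is the least multiple of 16 with $q^m\ge n$. Thus $q^m=O(n)$.

**Claim.** Every vector $x$ of length $t^m$ has a summary of at most $(q/2)^m$ numbers such that each entry of $\mathsf F^{\otimes m}x$ is an explicit linear combination of at most $\kappa=2^mt^{m/8}$ entries of $x$ and of the summary.

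To prove the claim, expand the factors of $\mathsf F^{\otimes m}$ as $\mathsf P\mathsf R+\mathsf S$ from left to right. Stop expanding a term as soon as it has $m/16$ factors $\mathsf P\mathsf R$. This gives at most $2^m$ terms, of two kinds.

- A term with fewer than $m/16$ factors $\mathsf P\mathsf R$ has $\mathsf S$ in every other position. Its rows have at most $t^{m/16}\cdot t^{m/16}$ nonzero entries. We evaluate it directly from $x$.
- Any other term has exactly $m/16$ factors $\mathsf P\mathsf R$, and its other factors are $\mathsf S$ or $\mathsf F$. Write it as $\mathsf X\mathsf Y$ by splitting these factors as $\mathsf P\cdot\mathsf R$, $\mathsf S\cdot\mathsf I$ and $\mathsf I\cdot\mathsf F$. We store $\mathsf Yx$, which has at most $t^m/8^m$ entries. The rows of $\mathsf X$ have at most $t^{m/8}$ nonzero entries.

The summary has at most $2^mt^m/8^m=(q/2)^m$ entries, which proves the claim. The claim also holds for $\mathsf F^{-1}$, which is a scaled row permutation of $\mathsf F$.

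Now write positions in base $q$. This turns $f_1,f_2$ into functions $\tilde f_1,\tilde f_2$ on $\mathbb Z_t^m$ supported on $\{0,\dots,q-1\}^m$. Their cyclic convolution has no wraparound, so
$$(f_1*f_2)(c)=\sum_{\substack{z\in\{0,\dots,2q-1\}^m\\ \sum_l z_lq^l=c}}(\tilde f_1*\tilde f_2)(z).$$
Each digit $z_l$ is determined modulo $q$ by the earlier digits. So this sum has at most $2^m$ terms, and they can be listed in $\tilde O(2^m)$ time.

We have $\tilde f_1*\tilde f_2=(\mathsf F^{-1})^{\otimes m}x$, where $x$ is the pointwise product of $\mathsf F^{\otimes m}\tilde f_1$ and $\mathsf F^{\otimes m}\tilde f_2$. Store the summaries for these three transforms, and compute entries of $x$ on demand. One entry of $f_1*f_2$ costs
$$\tilde O(2^m\kappa^2)=\tilde O\big((8t^{1/4})^m\big)=\tilde O(n^{1/3}).$$
The summaries hold $O(n/2^m)=O(n^{1-\gamma_1})$ numbers, where $\gamma_1=1/\log_2q$.

All arithmetic is exact. Every number is a sum of $n^{O(1)}$ products, each consisting of at most two input entries and $O(m)$ constants from a fixed finite subset of a number field. It therefore occupies $O(\log n)$ bits. ∎

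## 6. Gapped String Indexing: proof of Theorem 3

Number the text positions $0,\dots,n-1$. We may assume $0\le\alpha\le\beta<n$. Store two standard structures, each of $O(n)$ words:

- the suffix array with LCP information, which finds the suffix-array interval of a pattern $P$ in $O(|P|+\log n)$ time [MM93];
- a range-searching structure on the points (suffix rank, text position), which counts in $O(\log n)$ time and reports in $O(\log n)$ further time per point [Cha88].

Cut the suffix array into $R$ blocks of length $O(n/R)$. Call a set of text positions *aligned* if it is the content of a run of consecutive blocks. There are $O(R^2)$ aligned sets. The occurrences of a pattern form one aligned set, possibly empty, together with $O(n/R)$ *loose* positions.

For each loose occurrence of $P_1$, one range query finds its partners among all occurrences of $P_2$. For each loose occurrence of $P_2$, one range query finds its partners in the aligned set of $P_1$. So the pairs involving a loose position are counted in $\tilde O(n/R)$ time and reported in $\tilde O(n/R+\mathrm{occ})$ time.

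It remains to handle two aligned sets $Z_1$ and $Z_2$.

### Part (a)

Take $R=\lceil n^{\gamma_1/5}\rceil$, and also cut the text into $R$ segments of length $O(n/R)$. For each pair $Z_1,Z_2$ and each segment $I$, define for $0\le t<2n$
$$f_1(t)=\mathbf 1[\,n-1-t\in Z_1\cap I\,],\qquad f_2(t)=|Z_2\cap[0,t]|.$$
Either function can be evaluated by one range count, so neither is stored. We store only the summary from Lemma 8. All the summaries together take $O(R^5n^{1-\gamma_1})=O(n)$ words.

For $-1\le c<n$,
$$(f_1*f_2)(n-1+c)=\big|\{(i,j)\in(Z_1\cap I)\times Z_2:\ j-i\le c\}\big|.$$
Subtracting the value for $c=\alpha-1$ from the value for $c=\beta$ counts the answers that start in $I$. Over all segments this takes $\tilde O(Rn^{1/3})=\tilde O(n/R)$ time.

To report, visit each segment with a positive count and make a range query for each element of $Z_1$ in it. This costs $\tilde O(n/R)$ per reported pair. We may take $\delta_0=\gamma_1/6$. ∎

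### Part (b)

Assume $\varepsilon\le1$. Take $R=\lceil n^{\varepsilon/10}\rceil$ and $H=\lceil n^{\varepsilon/2}\rceil$. For each aligned set $Z$ and each power of two $\ell\le n$, let
$$Z^{(\ell)}=\{t:\ Z\cap[t,t+\ell)\ne\emptyset\}.$$
In particular $Z^{(1)}=Z$.

Apply Theorem 2, with parameter $\varepsilon/10$, to all the windows
$$(Z^{(\ell)}-t)\cap[0,H),\qquad 0\le t<2n .$$
There are $N=O(nR^2\log n)=O(n^{1+\varepsilon/4})$ windows, so $H\ge N^{\varepsilon/10}$ for large $n$. Preprocessing takes $O(N^{1+\varepsilon/10}H)=O(n^{1+\varepsilon})$ time and space.

Given a query, let $\ell$ be the largest power of two not exceeding $\beta-\alpha+1$. A position $i\in Z_1$ has a partner in $Z_2$ exactly when
$$i+\alpha\in Z_2^{(\ell)}\qquad\text{or}\qquad i+\beta-\ell+1\in Z_2^{(\ell)}.$$
Hence two disjointness queries decide whether a given block of $H$ text positions contains the start of an answer. Testing all $O(n/H)$ blocks takes $O(n/N^{\delta'})$ time, where $\delta'$ is the constant from Theorem 2.

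In each positive block, make a range query for each element of $Z_1$. There are at most $\mathrm{occ}$ positive blocks. The total query time is
$$O\big(|P_1|+|P_2|+n^{1-\delta'}+(n/R)\log n+\mathrm{occ}\cdot H\log n\big).$$
This proves (b) for any $\delta<\min(\delta',\varepsilon/10)$. ∎
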